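# Steady-State Conduction in the Periodic Lorentz Gas beyond the Small-Field Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar periodic Lorentz gas driven by an electric field $E$ and held at constant speed by a Gaussian thermostat. Chernov, Eyink, Lebowitz and Sinai constructed its steady state for sufficiently small $E$. We treat every field for which the scatterers are convex in Wojtkowski's sense and the free flights are bounded. For a table with finite horizon this includes the whole disc $|E|<\kappa_{\min}$, where $\kappa_{\min}$ is the least curvature of the scatterers. We prove that: (1) finitely many steady states, exponentially mixing up to a period, attract almost every orbit; (2) for $E\ne0$ each is singular and has strictly positive entropy production; (3) on an open dense set of fields, which includes all small fields when the horizon is finite, the currents are log-Lipschitz in $E$; (4) Ohm's law holds with remainder $O(|E|^2\log^2|E|)$; and (5) any number of steady states with differently directed currents can coexist. The proofs use densities of bounded variation on unstable curves and need no homogeneity strips.

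## I. Physical Background and Statement of Results

### (a) Introduction

A point particle moves in the plane outside a periodic array of disjoint convex scatterers, finitely many per cell, whose boundaries are $C^3$ and have curvature $\kappa>0$. Collisions are elastic, and between them
$$\dot q=v,\qquad \dot v=E-(E\cdot v)v,\qquad |v|=1. \tag{1}$$
Mass, charge and temperature are set equal to one.

The model is due to Moran and Hoover [20]. For finite horizon and sufficiently small $E$, Chernov, Eyink, Lebowitz and Sinai [8] proved that there is a unique steady state. They identified its entropy production with minus the sum of the Lyapunov exponents, and obtained the Kawasaki formula and Ohm's law $J=DE+o(|E|)$.

Later work added exponential mixing and more general forces [5, 10], infinite horizon [7], and Hölder dependence of the steady state on the force [14]. A recent survey is [13]. All these results require the force to lie below an unspecified threshold.

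Wojtkowski [24] showed that the model is uniformly hyperbolic in an explicit range. For discs of radius $\varrho$ the range is $\varrho|E|<1$, and beyond it elliptic orbits can occur. Bonetto, Daems and Lebowitz [2] suggested that this might allow an extension of [8] to larger fields. They also argued, from simulations and heuristics, that $J(E)$ is not smooth. We give such an extension, show that uniqueness does not survive it, and bound the irregularity of $J$.

Section (b) explains the mechanism, Section (c) states the results, and Section (d) discusses the loss of uniqueness. Part II contains the proofs.

### (b) Formal Arguments

We start from an observation of Wojtkowski [24]. Identify the plane with $\mathbb C$, fix a point $o$, and put
$$w=\big(e^{\bar E(q-o)}-1\big)/\bar E\qquad(w=q-o\ \text{ if }E=0). \tag{2}$$
By (1), $\arg v$ changes at the rate $-\operatorname{Im}(\bar Ev)$, so $\dot w=e^{\bar E(q-o)}v$ has constant direction. The map (2) is conformal, so locally the motion of $w$ is an ordinary billiard.

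Let $n$ be the outward normal of a scatterer and $r$ its counterclockwise arc length. The normal to the image of the scatterer has direction
$$s=\arg n+\operatorname{Im}\big(\bar E(q-o)\big),\qquad ds/dr=\kappa+E\cdot n. \tag{3}$$
The new billiard is therefore dispersing when $\kappa+E\cdot n>0$. Dissipation arises because lattice translations act on $w$ by similarities and not by isometries.

Let $M$ be the space of collisions modulo the lattice. Its coordinates are $r$ and the angle $\varphi\in[-\pi/2,\pi/2]$ from $n$ to the outgoing velocity. We write $T=T_E$ for the collision map, and $\tau=\tau_E$ and $\Delta=\Delta_E$ for the duration and displacement of the next flight. Let $\nu_0$ be the probability measure proportional to $\cos\varphi\,dr\,d\varphi$. The $w$-billiard preserves $\cos\varphi\,|dw|\,d\varphi$, which is proportional to $e^{E\cdot q}\nu_0$. Hence
$$\nu_0\big(e^{-E\cdot\Delta}\,h\circ T\big)=\nu_0(h) \tag{4}$$
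for bounded $h$. Each collision thus lowers the Gibbs entropy of a distribution by the mean of $E\cdot\Delta$.

Two remarks guide the proofs. First, the integral of $h\circ T$ along an unstable curve involves the expansion of that curve but not the Jacobian in (4). Strong dissipation is therefore no obstacle to estimating it. Second, the inverse of this expansion vanishes at grazing collisions but has bounded variation. A change of the field by $e$ then misplaces a mass $O(e)$ per collision. If only the last $O(\log(1/e))$ collisions matter, the steady state moves by $O(e\log(1/e))$.

### (c) Rigorous Results

We call $E$ *admissible* if:

- **(A1)** $\kappa+E\cdot n>0$ on every scatterer;
- **(A2)** every straight line parallel to $E$ meets the interior of a scatterer (every straight line, if $E=0$).

The set $\mathcal E$ of admissible fields is open. It contains the disc $|E|<\kappa_{\min}$ if the horizon is finite. For infinite horizon it contains the nonzero fields in that disc that are not parallel to a corridor.

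The *basin* of a probability measure $\nu$ on $M$ is the set of points whose empirical measures under $T$ converge weakly to $\nu$. A *steady state* is an invariant probability measure whose basin has positive $\nu_0$-measure. Its *current* is $J=\nu(\Delta)/\nu(\tau)$.

**Proposition 1.** *Let $E\in\mathcal E$. There is a partition (mod 0) of $M$ into $k=k(E)<\infty$ sets $X_i$ of positive $\nu_0$-measure, and there are linearly independent probability measures $\nu^1,\dots,\nu^k$, such that $T$ permutes the sets and the measures in the same way. With $p=k!$ the following hold.*

1. *For every probability density $\rho$, the measures $T^{pn}_*(\rho\nu_0)$ converge weakly to $\sum_i\nu_0(\rho1_{X_i})\,\nu^i$. The convergence is exponential for Lipschitz densities and observables.*
2. *Each $(T^p,\nu^i)$ has exponential decay of correlations for Lipschitz observables.*
3. *The steady states are the averages of the $\nu^i$ over the cycles of the permutation. Each is ergodic, and its basin is (mod 0) the union of the corresponding $X_i$. On that basin $q(t)/t\to J$.*

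As in [8], we denote by $\lambda^u,\lambda^s$ the Lyapunov exponents of $T$ divided by the mean flight time.

**Proposition 2.** *For $E\in\mathcal E\setminus\{0\}$, every steady state is singular with respect to $\nu_0$ and satisfies*
$$E\cdot J=-(\lambda^u+\lambda^s)>0 .$$

For small fields the strict inequality follows from Ohm's law. Dairbekov and Paternain [11] proved it without smallness for smooth Anosov thermostats on surfaces. Our argument is different from theirs: we show that an invariant density would have bounded variation, and that hyperbolicity excludes this.

Let $\mathcal E_{\rm reg}$ be the set of admissible fields near which $k(E)$ is constant.

**Proposition 3.** *The set $\mathcal E_{\rm reg}$ is open and dense in $\mathcal E$. It contains every field with $k(E)=1$, in particular $E=0$ if the horizon is finite. Near any point of $\mathcal E_{\rm reg}$ the number of steady states is constant, and they can be labelled so that each satisfies*
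$$|J(E)-J(\tilde E)|+|\nu_E(f)-\nu_{\tilde E}(f)|\le C_f\,|E-\tilde E|\log\frac1{|E-\tilde E|} \tag{5}$$
*for Lipschitz $f$. Whenever $k(E)=1$, the Kawasaki formula*
$$\nu_E(f)=\nu_0(f)+\sum_{n\ge1}\nu_0\big((1-e^{-E\cdot\Delta})\,f\circ T^n\big) \tag{6}$$
*holds for Lipschitz $f$ and for $f=\Delta$, with exponentially decaying terms.*

Thus every Hölder exponent below one is attained, whereas the exponent in [14] is small. The same modulus was found by Keller for expanding interval maps [17], and by Chernov and Dolgopyat for the equilibrium diffusion matrix as a function of the position of a scatterer [6].

**Proposition 4.** *If the horizon is finite, then as $E\to0$*
$$J(E)=DE+O\big(|E|^2\log^2|E|\big),\qquad D=\frac1{2\nu_0(\tau_0)}\sum_{n\in\mathbb Z}\nu_0\big((\Delta_0\circ T_0^n)\otimes\Delta_0\big).$$

Here $D$ is the diffusion matrix of the unforced gas [3, 8].

**Proposition 5.** *For every $m\ge2$ and $0<\varrho\le1/(10m)$ there is a periodic array of discs of radius at most $\varrho$, with finite horizon, for which the field $E=(1,0)$ has $m$ steady states whose currents point in $m$ different directions.*

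Several of the tools have known ancestors. Finiteness theorems for hyperbolic maps with singularities go back to Pesin and Sataev [21, 22]. Our growth estimate is a form of Chernov's one-step expansion [9], written for densities of bounded variation in the manner of Lasota and Yorke [19]. Our norms are modelled on those of [12, 14], but we apply them to the composition operator, which removes the restriction on the Jacobian made in [14]. Matching points that have the same position is also used in [4].

### (d) The Loss of Uniqueness

The tables of Proposition 5 satisfy the hypotheses of [8], so their steady state is unique for small $E$. The dynamics stays uniformly hyperbolic as the field grows to $(1,0)$, and there $|E|/\kappa_{\min}\le\varrho$ can be arbitrarily small. So no condition $|E|<c\,\kappa_{\min}$ with a universal $c>0$ implies uniqueness.

The reason is that the thermostat aligns the velocity with $E$ during long flights. A staircase of discs can then guide a narrow beam by glancing collisions, much as in lateral displacement arrays for colloids [16]. Different beams can follow different staircases forever.

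We do not decide whether $J$ is differentiable at $E\ne0$, or whether the logarithms above are necessary. Nor do we treat mixing of the flow, or the entropy and dimension formulas of [8] at large fields.

## II. Proofs

Throughout, $E$ ranges over a compact set $\mathcal K\subset\mathcal E$. The constants $c,C>0$ and $\vartheta\in(0,1)$ may change from line to line. Unless a dependence on an observable is evident, they depend only on the table and on $\mathcal K$. Tangential contacts count as collisions. Then $T$ is a bijection, with $T^{-1}=\iota T\iota$ for the reversal $\iota:\varphi\mapsto-\varphi$. We write $Ph=h\circ T$.

Section (a) reduces the response formulas to two estimates. Sections (b) and (c) develop the geometry. Sections (d)–(g) prove the propositions.

### (a) The Response Calculation

Put $\gamma_E=1-e^{-E\cdot\Delta_E}$. By (4), $\nu_0(\gamma_E)=0$ and
$$\nu_0(P^nf)=\nu_0(f)+\sum_{j=1}^n\nu_0(\gamma_E\,P^jf). \tag{7}$$
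Since $\Delta\circ\iota\circ T=-\Delta$ and $\iota$ preserves $\nu_0$, (4) also gives $\nu_0(\Delta)=\frac12\nu_0(\gamma_E\Delta)$.

Section (f) proves two estimates. The first holds locally uniformly on the set where $k(E)=1$, for $f$ Lipschitz or $f=\Delta_E$:
$$|\nu_0(\gamma_E\,P_E^nf)|\le C|E|\vartheta^n. \tag{8}$$
The second holds for finite horizon, small $E$ and $n\ge0$:
$$\big|\nu_0(\gamma_E\,P_E^n\Delta_E)-\nu_0\big((E\cdot\Delta_0)P_0^n\Delta_0\big)\big|\le C(n+1)|E|^2. \tag{9}$$

Letting $n\to\infty$ in (7) gives (6). In particular,
$$\nu_E(\Delta_E)=\tfrac12\nu_0(\gamma_E\Delta_E)+\sum_{n\ge1}\nu_0(\gamma_EP_E^n\Delta_E).$$
Apply (9) for $n\le C\log(1/|E|)$. For larger $n$ use (8) and the exponential decay of the terms defining $D$. By reversibility, the terms of index $n$ and $-n$ in $D$ are equal. We obtain
$$\nu_E(\Delta_E)=\nu_0(\tau_0)DE+O(|E|^2\log^2|E|).$$
Section (f) also gives $\nu_E(\tau_E)=\nu_0(\tau_0)+O(|E|\log(1/|E|))$, and Proposition 4 follows.

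### (b) Unstable Curves

A free trajectory is either straight or asymptotically parallel to $E$. On the torus it therefore accumulates on a full line of the kind named in (A2). So (A2) says that every free forward trajectory enters the interior of a scatterer. By compactness this condition is open in $E$, and the time needed is bounded on $\mathcal K$.

Choose a point $o$ in each scatterer $\Gamma$, periodically, and use (2) and (3). By (A1), $s$ is a coordinate on $\partial\Gamma$ and increases by $2\pi$ in one circuit. Thus $w(\partial\Gamma)$ is a convex oval. By the argument principle, $w$ maps $\Gamma$ bijectively onto the region it bounds. In particular, no flight returns to the scatterer from which it starts.

From now on we use the coordinates $(s,\varphi)$, and we write $a=s+\varphi$ for the outgoing direction. Then $M$ is a union of cylinders that does not depend on $E$. The position $q$ is a $C^2$ function of $(s,E)$, and $\nu_0$ has density proportional to $\cos\varphi/(\kappa+E\cdot n)$. Let $\overline M$ be the collision space of the whole plane.

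Consider a flight from the point $s$ of $\Gamma$ to the point $s_1$ of $\Gamma'$, and apply the map $w$ of $\Gamma$ to both scatterers. The normal at $s_1$ then has direction $s_1+b$, where $b=\operatorname{Im}(\bar E(o'-o))$. Let $\Theta(s,s_1,E)$ and $L$ be the direction and length of the chord, and let $R,R_1$ be the radii of curvature at its ends. The reflection law and differentiation of the chord give
$$a=\Theta,\qquad a_1=2s_1+b-\pi-\Theta,\qquad d\Theta=-A\,ds-B\,ds_1, \tag{10}$$
where
$$A=\frac{R\cos\varphi}{L},\qquad B=\frac{R_1\cos\varphi_1}{L}.$$
The lengths $L,R,R_1$ lie in $[c,C]$. Hence $\Theta$ is uniformly $C^2$ near every flight, *including the grazing ones*. Fix $K\ge1$ larger than the supremum of $A$ and $B$ over all flights, and put $\vartheta_0=K/(2+K)\ge1/3$.

**Lemma 1 (Local structure).** *For every $\eta>0$ there is $\delta>0$ such that each subset of $\overline M\times\mathcal K$ of diameter at most $\delta$ has a convex neighbourhood with the following properties. There are scatterers $\Gamma_0,\dots,\Gamma_l$, with $l\le C$, and $C^1$ functions $F_1,\dots,F_l$ such that:*

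1. *The next collision is with $\Gamma_j$ for the least $j$ with $F_j\ge0$, and with $\Gamma_0$ if there is no such $j$.*
2. *We have $|\nabla F_j|\le C$. On vectors with $0\le ds\le da$ and $dE=0$, the differential $dF_j$ has a fixed sign and $|dF_j|\ge c\,da$.*
3. *The flights to $\Gamma_j$ lie in a box in the variables $(s,s_1,E)$ which covers the $(s,E)$-range of the neighbourhood and has $s_1$-side at most $\eta$. On this box $\Theta$ is uniformly $C^2$ and $-\frac12\le A\le K$. If $j\ge1$, then also $|B|\le\eta$.*

*The constants $c,C$ do not depend on $\eta$.*

*Proof.* Follow one trajectory until it first enters the interior of a scatterer $\Gamma_0$. On the way it is tangent to $\Gamma_1,\dots,\Gamma_l$, in this order. The time is bounded and the scatterers are separated, so $l\le C$.

For nearby trajectories, let $F_j$ be the signed distance from the ray in the $w$-plane to the nearby parallel tangent of $w(\Gamma_j)$. We take it positive when the ray cuts $w(\Gamma_j)$. This gives (1). If $\ell\ge c$ is the distance along the ray to the point of tangency, then at fixed $E$
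$$dF_j=\pm(\ell\,da+R\cos\varphi\,ds),$$
which gives (2). In a small enough neighbourhood (3) holds by continuity, since $B=0$ at a tangency. Take for $\delta$ a Lebesgue number of a finite cover of $M\times\mathcal K$ by such neighbourhoods. ∎

Let $S$ consist of $\partial M$ and the points whose next collision is tangential. This set is closed. By the formula for $dF_j$, it is covered by $\partial M$ and finitely many $C^1$ curves with $d\varphi/ds\le-1$. Off $S$, the map $T$ is a $C^1$ diffeomorphism onto its image.

An *unstable curve* is a graph $W=\{a=u(s):s\in I\}\subset\overline M$ over an interval, with
$$2\le u'\le2+K,\qquad |u''|\le K_2\,(u')^2 .$$
The constant $K_2$ is fixed in the next lemma. We integrate over $W$ with respect to $da$ and put $|W|=\int_W1$. Since $d\varphi/ds\ge1$, we have $|W|\le2\pi$. The straight unstable curves, with $u'=2$, foliate $M$.

Suppose $W$ has diameter at most $\delta$. By Lemma 1, the set $I_j$ of points of $I$ that go to $\Gamma_j$ is an intersection of intervals, hence an interval. Let $W_j$ be the image of this part of $W$.

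**Lemma 2 (Images).** *If $K_2$ is large enough, independently of $\eta$, then each $W_j$ is an unstable curve $a_1=u_1(s_1)$, $s_1\in J_j$. Moreover*
$$\int_WPh=\sum_j\int_{W_j}g\,h,\qquad g=1-\frac2{u_1'}\le\min(\vartheta_0,B),\qquad |g'|\le2K_2. \tag{11}$$

*Proof.* The equation $u(s)=\Theta(s,s_1,E)$ has $s$-derivative $u'+A\ge3/2$. It therefore defines a $C^2$ inverse $s=\sigma(s_1)$ of the continuous map $s\mapsto s_1$, on an interval $J_j$. By (10),
$$\sigma'=-\frac B{u'+A},\qquad u_1=2s_1+b-\pi-u\circ\sigma,\qquad u_1'=2+\frac{Bu'}{u'+A}. \tag{12}$$
So $2\le u_1'\le2+K$ and $|d(u\circ\sigma)|=g\,du_1$. This gives the formula and the bound on $g$.

Put $z=\log u'$ and $z_1=\log u_1'$. By (12), $z_1$ is a smooth function of $(z,A,B)$, with
$$0\le\frac{\partial z_1}{\partial z}=g\,\frac A{u'+A}\le\vartheta_0^2. \tag{13}$$
The curvature condition reads $|z'|\le K_2u'$. Since $|\sigma'|u'=gu_1'$, we get
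$$|z_1'|\le\vartheta_0^3K_2u_1'+C\le K_2u_1'$$
for large $K_2$. Finally $|g'|=2|u_1''|/(u_1')^2\le2K_2$. ∎

### (c) Growth and Matching

In this section $h$ is a bounded Borel function on $\overline M$, not necessarily periodic. For curves $W,\tilde W$ over the same interval put
$$d(W,\tilde W)=\sup|u-\tilde u|+\eta_0\sup|\log u'-\log\tilde u'| .$$
Define
$$|h|_\beta=\sup_W\frac{|\int_Wh|}{|W|^\beta},\qquad [h]_\beta=\sup_{W,\tilde W}\frac{|\int_Wh-\int_{\tilde W}h|}{(1+N|W|)\,d(W,\tilde W)^\beta},\qquad \|h\|=|h|_{1/2}+[h]_{1/2}.$$
A small $\eta_0$ and a large $N$ will be fixed below. We use $\beta\in\{\frac12,1\}$, and also $|h|_0$.

Let $\gamma\ge0$ have bounded variation on $W$, counting the jumps to zero at the endpoints. For almost every $t$, the set $\{\gamma>t\}$ is, up to a null set, a finite union of subcurves $V$. We call these the *layers* of $\gamma$. The coarea formula gives
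$$\int_W\gamma h=\int_0^\infty\sum_V\Big(\int_Vh\Big)dt,\qquad \int_0^\infty\sum_V1\,dt=\tfrac12\operatorname{Var}\gamma,\qquad\int_0^\infty\sum_V|V|\,dt=\int_W\gamma .$$
We call the middle integral the *weight* of the layers. By Hölder's inequality, for any $\gamma$ of bounded variation and $0\le\beta\le1$,
$$\Big|\int_W\gamma h\Big|\le C|h|_\beta\,(\operatorname{Var}\gamma)^{1-\beta}\Big(\int_W|\gamma|\Big)^\beta. \tag{14}$$

**Lemma 3 (Growth).** *There is $\vartheta_1<1$ with the following property. If $x,y\ge0$ and $|\int_Vh|\le x+y|V|$ for all unstable curves $V$, then for all $W$*
$$\Big|\int_WPh\Big|\le\vartheta_1x+(y+Cx)|W| .$$

*Proof.* Suppose first that $W$ has diameter at most $\delta$. The layers of $g$ on $W_j$ have weight at most $\sup g+K_2|J_j|$. By Lemmas 1 and 2, the total weight is at most
$$\vartheta_0+l\eta+(l+1)K_2\eta .$$
Fix $\eta$ so that this is bounded by some $\vartheta_1<1$. This fixes $\delta$. The total length of the layers is $|W|$, by (11) with $h=1$. A general $W$ can be cut into at most $1+C|W|$ such pieces. ∎

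Iterating the lemma gives
$$\Big|\int_WP^nh\Big|\le|h|_0\,(\vartheta_1^n+C|W|). \tag{15}$$
Disintegrate $\nu_0$ along straight unstable curves, and on each of them approximate a given $\rho\in L^1(\nu_0)$ by step functions. Then (15) and Fatou's lemma yield
$$\limsup_{n\to\infty}|\nu_0(\rho\,P^nh)|\le C\|\rho\|_{L^1}|h|_0. \tag{16}$$

Call a family $f=f_E$ on $M$ a *chord function* if on each box of Lemma 1 it is given by a Lipschitz function of $(s,s_1,E)$, with uniform bounds. Examples are $\tau$, $\Delta$, and the functions $f$ and $f\circ T$ for Lipschitz $f$.

Since $s_1$ is monotone on each $I_j$, chord functions have uniformly bounded variation on unstable curves. So (14) gives
$$|\nu_0(fh)|\le C\sup_W(\operatorname{Var}_Wf)\,|h|_0. \tag{17}$$

**Lemma 4 (Matching).** *There are $\eta_0>0$ and $\vartheta_2<1$ such that, with $d=d(W,\tilde W)$ and $e=|E-\tilde E|$,*
$$\Big|\int_WP_Eh-\int_{\tilde W}P_{\tilde E}h\Big|\le\big(1+(N+C)|W|\big)(\vartheta_2d+Ce)^\beta[h]_\beta+C(d+e)^\beta|h|_\beta. \tag{18}$$
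*Here $C$ does not depend on $N$. For a chord function $f$ and fixed $N$, we also have*
$$\Big|\int_Wf_EP_Eh-\int_{\tilde W}f_{\tilde E}P_{\tilde E}h\Big|\le C_f(d+e)^\beta\big([h]_\beta+|h|_\beta\big),\qquad\int_W|f_E-f_{\tilde E}|\le C_fe. \tag{19}$$

*Proof.* Put $\varepsilon=d+e$. If $\varepsilon>\delta/4$, the claims follow from Lemma 3 and (14). Otherwise cut $I$ into at most $1+C|W|$ pieces, on each of which Lemma 1 applies to both curves and both fields. We work on one piece, and mark with a tilde the objects that belong to $(\tilde W,\tilde E)$.

*Step 1: the unmatched mass is $O(\varepsilon)$.* Let $s\in I_j$ be at distance at least $C_1\varepsilon$ from the ends of $I_j$, and let $s_1$ be its image. The function $\tilde u-\Theta(\cdot,s_1,\tilde E)$ is $O(\varepsilon)$ at $s$ and has slope at least $3/2$. So it vanishes at some $\tilde s=s+O(\varepsilon)$, with a constant independent of $C_1$.

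Each $F_i$ that enters the definition of $I_j$ has modulus at least $cC_1\varepsilon$ at $s$, by Lemma 1(2). For large $C_1$ it has the same sign at the point of $\tilde W$ over $\tilde s$. Hence $\tilde s\in\tilde I_j$.

Also $|\sigma'|\le K/2$ and $d\varphi_1/ds_1\ge1$, so $|\varphi_1|\le\pi/2-cC_1\varepsilon$. The perturbed chord therefore enters $\Gamma_j$ at $s_1$, rather than leaving it. Thus $s_1\in\tilde J_j$.

It follows that the part of $W_j$ over $J_j\setminus\tilde J_j$ has $\int g\le C\varepsilon$. The same holds with the curves exchanged.

*Step 2: the matched parts are closer.* Let $s_1\in J_j\cap\tilde J_j$, and write $d=d_0+\eta_0d_1$ for the two terms in $d$. Apply the mean value theorem to $u(\sigma)=\Theta(\sigma,s_1,E)$ and to the corresponding equation for $\tilde u$. With intermediate values $u'_*$ and $A_*$, we obtain $|\tilde\sigma-\sigma|\le C(d_0+e)$ and
$$\tilde u(\tilde\sigma)-u(\sigma)=\frac{A_*}{u'_*+A_*}\,(\tilde u-u)(\tilde\sigma)+O(e).$$
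The fraction has modulus at most $\vartheta_0$. By (12) and (13),
$$|\tilde u_1-u_1|\le\vartheta_0d_0+Ce,\qquad|\tilde z_1-z_1|\le\vartheta_0d_1+C(d_0+e).$$
Fix $\eta_0$ so that $\vartheta_2=\vartheta_0+C\eta_0<1$. Over any common interval, $W_j$ and $\tilde W_j$ are then at distance at most $\vartheta_2d+Ce$. Moreover $|\tilde g-g|\le C\varepsilon$.

*Step 3: summation.* Over $J_j\cap\tilde J_j$ use the same function $g(s_1)$ on both curves, and compare the two integrals layer by layer. Over all pieces, the layers have weight at most $1+C|W|$ and total length at most $|W|$. This gives the first term of (18).

What remains are the unmatched parts and the term with $\tilde g-g$. These are boundedly many integrals $\int\gamma h$ with $\operatorname{Var}\gamma\le C$ and $\int|\gamma|\le C\varepsilon$. By (14), they give the second term.

For the first bound in (19), repeat Step 3 with $gf$ in place of $g$. On $W_j$ this product is Lipschitz in $s_1$, and it changes by $O(\varepsilon)$ on passing to $\tilde W_j$.

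For the second bound take $\tilde W=W$. Outside a set of measure $O(e)$ we have $f_E(s)=f_{\tilde E}(\tilde s)+O(e)$, with $|\tilde s-s|\le Ce$. The oscillation of $f_{\tilde E}$ on $[s-Ce,s+Ce]$ has integral at most $Ce\operatorname{Var}f_{\tilde E}$. ∎

Fix $N$ so that $(1+C/N)\vartheta_2^{1/2}<1$, with the $C$ of (18). For $t\in\mathbb R^2$ let $h_t(x)=h(x+t)$ be the translate in the coordinates $(s,\varphi)$, with $h$ extended by zero for $|\varphi|>\pi/2$.

**Lemma 5 (A priori bounds).** *For $\beta\in\{\frac12,1\}$ and $e=|E-\tilde E|$,*
$$|P^nh|_0\le C|h|_0,\qquad\|P^nh\|\le C\vartheta^n\|h\|+C|h|_0, \tag{20}$$
$$[P^nh]_1\le\vartheta^n[h]_1+C|h|_1, \tag{21}$$
$$|P_E^nh-P_{\tilde E}^nh|_0\le Cne^\beta([h]_\beta+|h|_\beta), \tag{22}$$
$$|h_t-h|_0\le C|t|^\beta([h]_\beta+|h|_\beta). \tag{23}$$
*Multiplication by a Lipschitz function $f$ is bounded for $|\cdot|_0$ and for $\|\cdot\|$, with norm at most $C\|f\|_{\rm Lip}$. For a chord function $f$ we have $|f|_1+[f]_1\le C_f$ and $\|f\,Ph\|\le C_f\|h\|$.*

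*Proof.* By (18) with $e=0$,
$$[Ph]_\beta\le\vartheta[h]_\beta+C|h|_\beta .$$
Lemma 3 with $x=0$ gives $|Ph|_1\le|h|_1$, and (21) follows.

The first part of (20) is contained in (15). If $|W|\ge\vartheta_1^n$, then (15) also gives $|\int_WP^nh|\le C|h|_0|W|$. If $|W|<\vartheta_1^n$, iterate Lemma 3 starting from $|V|^{1/2}\le x+|V|/x$, with $x=(|W|/\vartheta_1^n)^{1/2}$. The two cases give
$$|P^nh|_{1/2}\le C\vartheta_1^{n/2}|h|_{1/2}+C|h|_0 .$$
Inserting this in the recursion for $[\cdot]_{1/2}$ proves (20).

For (22), write
$$P_E^n-P_{\tilde E}^n=\sum_{j<n}P_E^{n-1-j}(P_E-P_{\tilde E})P_{\tilde E}^j$$
and use (18) with $d=0$.

For (23), note that $(W+t)\cap\overline M$ is an unstable curve or is empty. After end pieces of length $O(|t|)$ are removed, it and $W$ lie over the same interval, at distance $O(|t|)$.

For Lipschitz $f$, the bounds on $|fh|_0$ and $|fh|_{1/2}$ follow from (14). To bound $[fh]_{1/2}$, use the layers of $f|_W$ on both curves, and apply (14) to $f|_{\tilde W}-f|_W$. The statements on chord functions follow from (14) and (19), since $|1|_1+[1]_1\le C$. ∎

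### (d) Existence of the Steady States

We now restrict to complex-valued periodic functions, and identify two functions if they agree almost everywhere on every unstable curve. Let $\mathcal B$ be the completion of the space of bounded Borel functions with $\|h\|<\infty$.

The norm $\|\cdot\|$ is lower semicontinuous under convergence of all the integrals $\int_Wh$. In particular $|\cdot|_0$ remains a norm on $\mathcal B$.

**Lemma 6 (Spectral decomposition).** *On $\mathcal B$,*
$$P^n=\sum_\zeta\zeta^n\Pi_\zeta+O(\vartheta^n), \tag{24}$$
*where the sum is finite, $|\zeta|=1$, and the $\Pi_\zeta$ are projections of finite rank. Every element in the range of $\Pi=\sum_\zeta\Pi_\zeta$ equals $\Pi f$ for some Lipschitz $f$.*

*Proof.* Trim each curve so that the ends of its interval lie on a grid of mesh $\varepsilon$. By the Arzelà–Ascoli theorem, the trimmed curves lie within $d$-distance $\varepsilon$ of a finite family $V_i$. Thus
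$$|h|_0\le\max_i\Big|\int_{V_i}h\Big|+C\varepsilon^{1/2}\|h\|,$$
and the unit ball of $\mathcal B$ is totally bounded for $|\cdot|_0$.

Hennion's theorem [15] states that this property and (20) bound the essential spectral radius by $\vartheta$. The powers of $P$ are bounded, so there are no Jordan blocks on the unit circle. This proves (24). At this stage its constants may depend on $E$.

The operator $\Pi$ is a limit of powers of $P$, so it is bounded for $|\cdot|_0$. By (23), mollifications of $h$ converge to $h$ in $|\cdot|_0$. Hence the images of Lipschitz functions are dense in the finite-dimensional range of $\Pi$, and so they fill it. ∎

**Lemma 7 (Peripheral eigenfunctions).** *For Lipschitz $f$, the averages $m^{-1}\sum_{n<m}\zeta^{-n}P^nf$ converge almost everywhere on each unstable curve, to a bounded function that represents $\Pi_\zeta f$. The range of $\Pi$ is spanned by the indicators of a finite partition $X_1,\dots,X_k$, which $P$ permutes.*

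*Proof.* Put $f_n=\zeta^{-n}P^nf$, $\mathcal A_m=m^{-1}\sum_{n<m}f_n$ and $\psi=\Pi_\zeta f$. By (24), $\mathcal A_m=\psi+O(1/m)$ in $\mathcal B$.

Fix $W$, and let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(W)$. The $\mathcal A_m$ are uniformly bounded and their integrals over subcurves converge. So they converge weakly to a bounded function $\psi_W$.

Since $f_n\bar f_{n+j}=P^n(f\bar f_j)$, we have, uniformly in $n$,
$$\sum_{j<m}\langle f_n,f_{n+j}\rangle=m\,b_n+O(1),\qquad b_n=\int_WP^n(f\bar\psi).$$
Dividing by $m$ shows that $b_n=\langle f_n,\psi_W\rangle$. By (24), $\sum_{n<m}b_n=mb_*+O(1)$ for some $b_*$, and weak convergence gives $b_*=\|\psi_W\|_2^2$. Therefore
$$m^2\|\mathcal A_m\|_2^2=2\operatorname{Re}\sum_{n<m}(m-n)b_n+O(m)=m^2b_*+O(m).$$
Since also $\langle\mathcal A_m,\psi_W\rangle=b_*+O(1/m)$, we get $\|\mathcal A_m-\psi_W\|_2^2=O(1/m)$.

This gives almost everywhere convergence along the squares, and then along all $m$ by boundedness. The pointwise limit, set to zero where it does not exist, is a Borel function on $M$ that represents $\psi$.

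Next take two such eigenfunctions, coming from $f$ and $f'$. Their product is a bounded pointwise limit of averages of unimodular multiples of $P^n(f\,P^jf')$ and $P^n(f'P^jf)$. These are uniformly bounded in $\mathcal B$ by Lemma 5. So the product has finite norm, and it is either zero or a peripheral eigenfunction.

The range of $\Pi$ is thus a finite-dimensional algebra of bounded functions. It contains the constants and is closed under conjugation, so it is spanned by the indicators of a finite partition. On it $P$ is multiplicative and invertible, so $P$ permutes these indicators. ∎

*Proof of Proposition 1.* Each $X_i$ has positive $\nu_0$-measure. Otherwise the mollifications of $1_{X_i}$ would vanish, and so would $|1_{X_i}|_0$. With $p=k!$ we have
$$P^{pn}h=\Pi h+O(\vartheta^n\|h\|),\qquad\Pi h=\sum_i\nu^i(h)1_{X_i}, \tag{25}$$
for certain linear functionals $\nu^i$. For bounded $h\in\mathcal B$ and any probability density $\rho$ supported in $X_i$, it follows that
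$$\nu^i(h)=\lim_n\nu_0(\rho\,P^{pn}h),\qquad|\nu^i(h)|\le C|h|_0. \tag{26}$$
The inequality comes from (16).

On Lipschitz functions the $\nu^i$ are positive and normalized, so they define probability measures. These are linearly independent by Lemma 6. Statement 1 follows from (25), (26) and (17). It also shows that $k$ does not depend on the choice of $\mathcal K$.

For open $U$, weak convergence and (16) give $\nu^i(U)\le C|1_U|_0$. By Lemma 1(2), the $\varepsilon$-neighbourhood of $S$ meets each unstable curve in length $O(\varepsilon)$. Its $\nu^i$-measure is therefore $O(\varepsilon)$, and $T$ is continuous $\nu^i$-almost everywhere.

Pushing (26) forward by $T$ now shows that $T$ permutes the $\nu^i$ as it permutes the $X_i$. Consequently chord functions and all iterates of $T$ are continuous $\nu^i$-almost everywhere. On bounded functions in $\mathcal B$ with this continuity property, the functional $\nu^i$ agrees with the integral.

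For Lipschitz $f$ and $f'$, (26) gives
$$|\nu^i(f'P^{pn}f)-\nu^i(f')\nu^i(f)|=|\nu^i(f'(P^{pn}f-\Pi f))|\le C\vartheta^n\|f\|_{\rm Lip}\|f'\|_{\rm Lip}.$$
This is statement 2, and it makes the cycle averages ergodic.

Lemma 7 with $\zeta=1$ shows that the Birkhoff averages of $f$ converge, almost everywhere on $X_i$, to the corresponding cycle average of the $\nu^j(f)$. This identifies the basins. As they cover almost all of $M$, there are no other steady states. On each basin the averages of $\Delta$ and $\tau$ converge as well, because these functions are bounded and almost everywhere continuous. Hence $q(t)/t\to J$. ∎

### (e) Entropy Production

**Lemma 8 (No invariant density).** *If $E\in\mathcal E$ and $E\neq0$, then $T$ has no invariant probability measure of the form $\rho\nu_0$.*

*Proof.* Suppose it has one. By (4), $\rho\circ T=\rho\,e^{E\cdot\Delta}$. So the function $G=\rho\,e^{-E\cdot q}$ on $\overline M$ is $T$-invariant.

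*Step 1: $G$ has bounded variation.* We use Maharam's extension of a nonsingular map. Let $\widehat M$ be the quotient of $\overline M\times(0,\infty)$ by the lattice, where a lattice vector $\mathbf l$ translates $x$ and multiplies $y$ by $e^{-E\cdot\mathbf l}$. The map $\widehat T(x,y)=(Tx,y)$ preserves $\mu=e^{E\cdot q}\nu_0\otimes dy$. The set $\Omega=\{y<G(x)\}$ is invariant and has measure one.

Take $f\in C^1_c(\widehat M)$ with $0\le f\le1$, and let $f_m$ be its $m$-th Birkhoff average. The functions $f(\cdot,y)$ are uniformly Lipschitz on $\overline M$. By (21), $[f_m(\cdot,y)]_1\le C+C_f/m$, where $C$ does not depend on $f$. Put
$$h(x,y)=f_m(x,y)-f_m(x+t,y).$$
By (23), $|h(\cdot,y)|_0\le C|t|$ for all $y$, once $m$ is large.

Invariance gives $\mu(1_\Omega h)=\mu(1_\Omega\,h\circ\widehat T^n)$ for every $n$. Let $n\to\infty$, apply (16) for each $y$, and integrate in $y$ using Fatou's lemma. We obtain
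$$|\mu(1_\Omega h)|\le C|t| .$$

By von Neumann's ergodic theorem, $f_m$ converges in $L^2(\mu)$ to a function $f^*$ with $\|f^*-1_\Omega\|_2\le\|f-1_\Omega\|_2$. Let $m\to\infty$ and then $f\to1_\Omega$, along almost everywhere convergent subsequences. Translations are nonsingular and $\mu(\Omega)=1$, so dominated convergence applies. Integration in $y$ then gives
$$\int_M\big(G(x)-G(x+t)\big)_+\,e^{E\cdot q}\,d\nu_0\le C|t|. \tag{27}$$

In the rest of the proof, measure the lengths $L$ and $R$ with $o=0$ in (2). This does not change $A$ or $B$. Put $\omega=R\cos\varphi$, which is proportional to the density of $e^{E\cdot q}\nu_0$. Using (27) for $t$ and $-t$, we see that $G$ has locally bounded variation in the interior of $\overline M$. We also see that the periodic measure $\omega|DG|$ has finite mass on $M$.

*Step 2: $DG=0$.* Write $(\partial_\varphi G,-\partial_sG)=\xi\,|DG|$, where $\xi$ is a unit vector field. We use two standard properties of such functions [1].

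- On a $C^1$ curve, $\xi$ is tangent to the curve $|DG|$-almost everywhere.
- The measure $\xi|DG|$ transforms under $C^1$ diffeomorphisms as a one-dimensional current, up to sign.

Since $G\circ T=G$, the second property implies that $\xi(Tx)$ is parallel to $DT\xi(x)$ off $S$. It also implies that, for Borel sets $Y$ disjoint from $S$,
$$\int_{TY}\omega\,|ds(\xi)|\,d|DG|=\int_Y(\omega\circ T)\,|ds_1(DT\xi)|\,d|DG| .$$

Let $Y^+\subset M$ be the set where $\xi$ lies in the cone $ds\,d\varphi\ge0$. The curves covering $S\setminus\partial M$ are strictly decreasing, so $|DG|(Y^+\cap S)=0$ by the first property.

By (10), $B\,ds_1=-(da+A\,ds)$ and $d\varphi_1=ds_1-da$. Hence the cone is invariant, and on it
$$(\omega\circ T)\,|ds_1|=\omega\,|ds|+L\,|da|,\qquad da\ne0 .$$
Thus $TY^+\subset Y^+$ up to a null set. As $T$ is injective on $M$,
$$\int_{Y^+}\omega|ds(\xi)|\,d|DG|\ \ge\ \int_{Y^+}\omega|ds(\xi)|\,d|DG|+\int_{Y^+}L|da(\xi)|\,d|DG| .$$
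The left side is finite, so $|DG|(Y^+)=0$. The same argument for the invariant function $G\circ\iota$ disposes of the cone $ds\,d\varphi\le0$. Hence $DG=0$.

*Step 3: contradiction.* On each scatterer, $\rho$ is now a constant multiple of $e^{E\cdot q}$. So $\rho$ attains a positive maximum on $M$, at a position where $n=E/|E|$. Flights that start near this position with $\varphi$ near $0$ have $E\cdot\Delta\ge c$. For those starting close enough, $\rho\circ T=\rho\,e^{E\cdot\Delta}$ exceeds the maximum of $\rho$. This is impossible on a set of positive measure. ∎

*Proof of Proposition 2.* Let $\nu$ be a steady state, and let $X$ be the union of the $X_i$ in its cycle. Put $F=E\cdot\Delta$ and $F^{(n)}=\sum_{j<n}P^jF$. By Lemma 5, $F1_X=F\,P1_X$ belongs to $\mathcal B$. So (24), (17) and Proposition 1 give
$$\nu_0\big(1_XF^{(n)}\big)=n\,\nu_0(X)\,\nu(F)+O(1).$$
By (4), the left side equals $\nu_0(\rho_n\log\rho_n)$, where $\rho_n$ is the density of $T^n_*(1_X\nu_0)$.

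If $\nu(F)\le0$, these entropies are bounded above, so the $\rho_n$ are uniformly integrable. The weak limit $\nu_0(X)\nu$ of their Cesàro means is then absolutely continuous, contrary to Lemma 8. Hence $E\cdot J=\nu(F)/\nu(\tau)>0$.

The absolutely continuous part of $\nu$ is invariant, so it vanishes by Lemma 8.

Finally, (10) gives $\|DT\|\le C/\cos\varphi_1$, and reversal gives the corresponding bound for $T^{-1}$. We saw in Section (d) that $\nu(\cos\varphi<\varepsilon)\le C\varepsilon$. So Oseledets' theorem applies, and the logarithm of the density of $\nu_0$ is $\nu$-integrable. By (4), the sum of the exponents of $T$ is $\nu(\log|\det DT|)=-\nu(F)$. Division by $\nu(\tau)$ completes the proof. ∎

### (f) Dependence on the Field

Let $\mathcal K$ be a small closed disc about $E_0\in\mathcal E$. The space $\mathcal B$ and the bounds (20) do not depend on $E\in\mathcal K$. By (22), $P_E\to P_{E_0}$ in norm as operators from $(\mathcal B,\|\cdot\|)$ to $(\mathcal B,|\cdot|_0)$.

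Together with the total boundedness shown in Lemma 6, these are the hypotheses of the Keller–Liverani theorem [18]. Its conclusion is as follows. Let $\vartheta_3<1$ exceed both the $\vartheta$ of (20) and the radius of the non-peripheral spectrum of $P_{E_0}$. For $E$ near $E_0$, the spectral projection $\Pi_E'$ of $P_E$ for $\{|z|>\vartheta_3\}$ has rank $k(E_0)$, and
$$\|P_E^n(1-\Pi_E')\|\le C\vartheta_3^n$$
uniformly in $E$.

*Proof of Proposition 3.* It follows that $k(E)\le k(E_0)$ near $E_0$, with equality exactly when $\Pi'_E=\Pi_E$. So $k$ is constant near any point where it attains its minimum over an open set. Hence $\mathcal E_{\rm reg}$ is open and dense, and it contains every field with $k=1$. For finite horizon, $T_0$ is mixing with respect to $\nu_0$ by Sinai's theorem [23, 9], so $k(0)=1$.

Now let $E_0\in\mathcal E_{\rm reg}$. Then (25) holds with uniform constants near $E_0$. For a chord function $f$, (19), (20) and (22) with $\beta=1$ give
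$$|P_E^nf_E-P_{\tilde E}^nf_{\tilde E}|_0\le C(n+1)e,\qquad e=|E-\tilde E|. \tag{28}$$
Take $n$ to be a multiple of $p$ of size $C\log(1/e)$. Then
$$|\Pi_Ef_E-\Pi_{\tilde E}f_{\tilde E}|_0\le C\varepsilon,\qquad\varepsilon=e\log(1/e). \tag{29}$$
For $k=1$ this is the required estimate. For $k>1$ we still have to match the components.

The matrix $H(E,\tilde E)$ with entries $H_{ij}=\nu_E^i(1_{X_j(\tilde E)})$ is stochastic, where $\nu^i_E$ is the functional in (26). Let $\vec\nu_E(f)$ be the vector with entries $\nu^i_E(f_E)$. Applying $\nu_E^i$ to (29) gives
$$\vec\nu_E(f)=H(E,\tilde E)\,\vec\nu_{\tilde E}(f)+O(\varepsilon). \tag{30}$$

By Lemma 6, there are Lipschitz functions $f^j(s,\varphi)$ with $\Pi_{E_0}f^j=1_{X_j(E_0)}$. Let $Z_E$ be the matrix with columns $\vec\nu_E(f^j)$, so that $Z_{E_0}=I$. By (30), $I=H(E_0,E)Z_E+o(1)$ as $E\to E_0$. Hence $Z_E^{-1}$ is bounded near $E_0$. Using (30) twice, we obtain
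$$H(\tilde E,E)\,H(E,\tilde E)=I+O(\varepsilon).$$
So each column of $H(E,\tilde E)$ has an entry at least $1-C\varepsilon$. These entries lie in different rows, because the rows sum to one. Thus $H(E,\tilde E)$ is within $O(\varepsilon)$ of a permutation matrix.

Taking $\tilde E=E_0$, we can label the components so that $Z_E$ is close to $I$. With these labels, (30) forces the permutation to be the identity for all $E,\tilde E$ near $E_0$. Therefore
$$\nu_E^i(f_E)=\nu_{\tilde E}^i(f_{\tilde E})+O(\varepsilon)$$
for every chord function.

Applied to $f^j\circ T_E$, this shows that the permutation induced by $T_E$ is locally constant. Applied to $\Delta$, $\tau$ and Lipschitz $f$, it gives (5).

It remains to prove the estimates used in Section (a). Let $k(E)=1$. On unstable curves $\operatorname{Var}\gamma_E\le C|E|$, and $\nu_0(\gamma_E)=0$. So (17) and (25) give (8). With $\Delta_0$ in place of $\gamma_E$, they give the decay of the terms defining $D$.

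For (9), write each integral in the coordinates $(s,\varphi)$ of its own field. The two densities of $\nu_0$ differ by $O(|E|)$. By (19),
$$\|\gamma_E-E\cdot\Delta_0\|_{L^1}\le C|E|^2 .$$
Up to $O(|E|^2)$, the left side of (9) is therefore
$$\big|\nu_0\big((E\cdot\Delta_0)(P_E^n\Delta_E-P_0^n\Delta_0)\big)\big|,$$
computed in the coordinates of the zero field. By (17) and (28), this is at most $C(n+1)|E|^2$. This completes the proofs of Propositions 3 and 4. ∎

### (g) Coexisting Steady States

We prove Proposition 5. Let $E=(1,0)$, $q=(x,y)$ and $v=(\cos\theta,\sin\theta)$. Between collisions $\dot\theta=-\sin\theta$. So while $|\theta|<\pi/2$, the quantities $Y=y+\theta$ and $e^x\sin\theta$ are constant.

*Columns.* A column of height $c$ consists of the discs of radius $\varrho$ centred at the points $(x_i,c+n)$, $n\in\mathbb Z$. We place columns at $x_i=2iL$, where $L$ now denotes a large integer.

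A particle that arrives horizontally at height $y$, with $\varrho\cos0.6<|y-c|\le\varrho$, leaves with
$$Y=\Psi_c(y)=y+2\operatorname{sign}(y-c)\arccos\big(|y-c|/\varrho\big).$$
Its outgoing angle is less than $1.2$ in modulus. It clears the column without a second collision, because $2\varrho\tan1.2<1-2\varrho$. Put $\Psi_c(y)=y$ for particles that miss the column, and $\Psi_c(y+1)=\Psi_c(y)+1$.

The outgoing $Y$ depends continuously on the incoming data, also at grazing, and $|\theta|$ decays exponentially between columns. So as $L\to\infty$, the action of a fixed finite sequence of columns on $Y$ converges to the composition of the maps $\Psi_c$. The convergence is uniform on any compact interval whose successive images stay farther than $\varrho\cos0.6$ from the heights of the centres.

*Blocks.* Fix $y_0\in\frac1m\mathbb Z$, and put $y_1=y_0+1$. For a small $\varepsilon_0$, let $I(y)=[y-\varepsilon_0,y+\varepsilon_0]$. We build a block of columns that maps $I(y_0)$ into the interior of $I(y_1)$.

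The first column has height $y_0-\varrho\cos\frac12$. It sends $y_0$ to $y_1$, and $I(y_0)$ into $[y_1-\varepsilon_1,y_1+\varepsilon_1]$ with $\varepsilon_1=O(\varepsilon_0)$. We call this the *jump*.

Choose $\delta_1>0$ so that $\varepsilon_2=2\arccos(1-\delta_1/\varrho)<\varepsilon_0$. A column with a disc whose top is at height $t$ maps $[t-\delta_1,t]$ into $[t,t+\varepsilon_2]$, and it fixes the heights just above $t$. Use such columns, with $t$ increasing from $y_1-\varepsilon_1$ to $y_1+\varepsilon_1$ in steps of at most $\delta_1$. They sweep our interval into $[y_1+\varepsilon_1,\,y_1+\varepsilon_1+\varepsilon_2]$.

Next use columns with a disc whose bottom is at height $t$, with $t$ decreasing from $y_1+\varepsilon_1+\varepsilon_2$ to $y_1$ in steps of at most $\delta_1$. They sweep the interval into $[y_1-\varepsilon_2,y_1]$, which lies in the interior of $I(y_1)$.

For small $\varepsilon_0$, all discs of the block lie within $3\varrho\le0.3/m$ of the heights $y_0+\mathbb Z$. So the block fixes $I(y)$ for every $y\in\frac1m\mathbb Z$ not congruent to $y_0$ modulo 1.

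*Beams.* For $j=1,\dots,m$ in turn, take $j$ copies of the block with $y_0=j/m$. Repeat the whole sequence periodically in $x$, and call the period $\Lambda$.

For large $L$, consider the particles that cross $x=-L$ with $Y\in I(j/m)$ and $|\theta|\le1/L$. They cross $x=\Lambda-L$ with $Y\in I(j/m+j)$ and $|\theta|\le1/L$, and so on forever. We call this family the $j$-th beam. Along it $\dot x\ge\cos1.2$ and $y/x\to j/\Lambda$. Its collisions fill a set of positive $\nu_0$-measure.

*Finite horizon.* Let $O$ be the complement of the discs and of the closures of the forward beams and their lattice translates. We claim that, for small $\varepsilon_0$ and large $L$, every straight line meets either $O$ or the interior of a disc.

Fix a small $\varepsilon>0$. Over each stretch $x_i-L\le x<x_i-\varrho$, we may assume that the beams lie in the strips $\operatorname{dist}(y,\frac1m\mathbb Z)\le\varepsilon$. A nonvertical line that avoids $O$ stays in one strip over each stretch, so its slope is at most $2\varepsilon/(L-\varrho)$ in modulus. Between stretches its height changes by at most $3\varepsilon$. If $5\varepsilon<1/m$, it therefore stays in the same strip for all $x$, and it is horizontal. If also $\varepsilon<\varrho(1-\cos\frac12)$, it cuts a jump disc.

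On a vertical line, taken modulo 1, the complement of $O$ lies in the strips, one chord of a disc, and the section of at most one jumping beam. That section is arbitrarily short for small $\varepsilon_0$ and large $L$. The total length is thus less than one, which proves the claim.

By compactness there is $\eta_1>0$ such that every line missing the interiors of the discs contains the centre of a ball of radius $\eta_1$ that lies in $O$. Take any $\mathbb Z^2$-periodic array of discs with finite horizon, and scale it by $1/n$. Add to our table those of its discs that lie in $O$. For large $n$ they have radius less than $\varrho$ and block all the remaining lines. They do not touch the beams.

The final table has finite horizon and $\kappa_{\min}\ge1/\varrho>1$, so $E$ is admissible. By Proposition 1, each beam meets the basin of some steady state. The current of that state is nonzero and parallel to $(\Lambda,j)$. These $m$ directions are distinct. ∎
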